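# The fourth moment of quadratic Dirichlet $L$-functions with error term $O(X)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $\sum_{d\le X}L(\frac12,\chi_{8d})^4=XQ(\log X)+O(X)$, where $d$ runs over odd squarefree integers and $Q$ is the conjectured polynomial of degree 10. This confirms ten of its eleven coefficients. The best previous result confirmed four, and only for a smoothed sum. The same error term holds for the shifted moment, with shifts in a region independent of $X$.

## 1. Introduction

Throughout, $d$ denotes an odd positive squarefree integer, and $\chi_{8d}=(\frac{8d}{\cdot})$. Conrey, Farmer, Keating, Rubinstein and Snaith [2] conjectured that
$$\sum_{d\le X}L(\tfrac12,\chi_{8d})^4=XQ(\log X)+o(X)\tag{1.1}$$
for an explicit polynomial $Q$ of degree 10. The analogous formulas for the first three moments are known (see [9]).

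### Previous results

* Shen [7], following Soundararajan and Young [10], obtained the leading term of (1.1) under GRH, with error $O(X(\log X)^{9.75+\varepsilon})$.
* Shen and Stucky [8], building on Li [6], proved a smoothly weighted version of (1.1) unconditionally, with error $O(X(\log X)^{6+\varepsilon})$. They also allow shifts of size $1/\log X$. To our knowledge this is the best previous result.

In the parallel problem for twists of a cusp form, Jiang, Shen and Tang [5] obtained the error $O(X(\log\log X)^5)$ for a smoothed second moment of derivatives, using shifts of size $1/\log\log X$.

### New results

Put
$$g(\alpha)=\Big(\frac8\pi\Big)^{\alpha/2}\frac{\Gamma(\frac14+\frac\alpha2)}{\Gamma(\frac14)},\qquad \Lambda_d(\alpha)=d^{\alpha/2}g(\alpha)L(\tfrac12+\alpha,\chi_{8d}).$$
The function $\Lambda_d$ is entire and even, and $\Lambda_d(0)=L(\frac12,\chi_{8d})$. For $u\in\mathbb C^4$ let $\tau_u(n)=\sum_{n_1n_2n_3n_4=n}\prod_j n_j^{-u_j}$. Define, by meromorphic continuation from $\Re u_j>0$,
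$$D(u)=\frac4{\pi^2}\sum_{n\text{ odd square}}\frac{\tau_u(n)}{\sqrt n}\prod_{p\mid n}\frac p{p+1},\qquad \mathcal D(u)=D(u)\prod_{j=1}^4g(u_j).$$
Writing $\nu u=(\nu_1u_1,\dots,\nu_4u_4)$, set
$$M(u,y)=\sum_{\nu\in\{\pm1\}^4}\mathcal D(\nu u)\,e^{y\,\nu\cdot u/2}.$$
This is the main term predicted in [2]; compare [8, Theorem 1.1]. It is holomorphic near $\Re u=0$, and $M(0,y)$ is a polynomial in $y$ (Lemma 5). The polynomial in (1.1) is determined by $Q(y)+Q'(y)=M(0,y)$.

**Theorem 1.** Unconditionally, for $X\ge1$,
$$\sum_{d\le X}L(\tfrac12,\chi_{8d})^4=XQ(\log X)+O(X).$$

**Theorem 2.** There is an absolute constant $c>0$ such that, for every $T_0\ge1$,
$$\sum_{d\le X}\prod_{j=1}^4\Lambda_d(u_j)=\int_1^XM(u,\log t)\,dt+O_{T_0}(X),$$
uniformly for $X\ge1$, $|\Re u_j|\le c$ and $|\Im u_j|\le T_0$.

**Corollary 3.** (a) Let $q_{10}$ be the leading coefficient of $Q$. If $H\le X$ and $H(\log X)^{10}/X\to\infty$, then
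$$\sum_{X<d\le X+H}L(\tfrac12,\chi_{8d})^4\sim q_{10}H(\log X)^{10}.$$

(b) For each real $t\ne0$ there is $c(t)>0$ such that, for $X\ge2$,
$$\sum_{d\le X}|L(\tfrac12+it,\chi_{8d})|^4=c(t)X(\log X)^4+O_t(X(\log X)^3).$$

We do not prove the full conjecture (1.1): the constant term of $Q$ contributes at the size of our error term.

### Method and credits

We use Soundararajan's Poisson summation and squarefree sieve [9], and Li's idea [6] of enlarging the family by squares of primes. We read off the non-diagonal main terms from functional equations, as in Diaconu–Goldfeld–Hoffstein [3] and Čech [1]. Test functions that vanish at unwanted poles appear in Young [12]. Shen and Stucky note that this device costs too many logarithms in their setting.

There are two new ingredients.

1. After multiplication by $u_1u_2(u_1^2-u_2^2)$, a product of two $L$-functions satisfies a mean-square bound with no logarithmic loss (Proposition 10). This factor is reproduced by Poisson summation, because the dual Dirichlet series contains reciprocals of zeta functions; see (3.4).
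2. Once the main terms are annihilated by a polynomial, the moment decays exponentially away from the self-dual range (Proposition 11). This decay lets us divide by the polynomial again at only a constant cost (Lemma 12). It also lets us remove the smooth weight.

## 2. Preliminaries

### Notation

For vectors, $x\cdot u=\sum x_ju_j$ and $|x|$ is the Euclidean norm. We put $|x|_1=\sum|x_j|$, $\langle x\rangle=1+|x|$ and $\mathbf 1=(1,1,1,1)$. A 4-vector is split into two pairs as $x=(x',x'')$.

The symbol $\int_{(c)}$ denotes integration of each variable over the line with real part $c$, and includes a factor $1/2\pi i$ for each variable. All contour shifts below involve a rapidly decreasing test function against functions of polynomial growth in vertical strips. The sum $\sum^*_{m\sim X}$ is over squarefree integers of either sign with $X\le|m|<2X$.

Put
$$\delta(u_1,u_2)=u_1u_2(u_1^2-u_2^2),\qquad \Delta(u)=\delta(u')\delta(u''),\qquad \Delta^+(u)=\prod_ju_j\prod_{i<j}(u_i^2-u_j^2).$$
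These polynomials are odd in each variable, and $\Delta$ divides $\Delta^+$. Direct calculation gives
$$\frac{16\,\Delta(u)}{\prod_{i\le j}(u_i+u_j)}=\frac1{(u_1+u_3)(u_2+u_4)}-\frac1{(u_1+u_4)(u_2+u_3)}.\tag{2.1}$$

### Quoted facts

For an integer $m\ne0$, let $L_m(\alpha)$ be the continuation of $\sum_{n\text{ odd}}(\frac mn)n^{-1/2-\alpha}$. It is entire, except for a simple pole at $\alpha=\frac12$ when $m$ is a square. We have $L_{2d}(\alpha)=L(\frac12+\alpha,\chi_{8d})$ and
$$L_{mr^2}(\alpha)=L_m(\alpha)\prod_{p\mid r,\ p>2}\Big(1-\Big(\frac mp\Big)p^{-1/2-\alpha}\Big).\tag{2.2}$$

**(F1)** For squarefree $m$, the usual functional equation reads $L_m(-\alpha)=|m|^\alpha\psi_m(\alpha)L_m(\alpha)$. Here $\psi_m$ collects the gamma factors and the factors at 2. It is holomorphic and $O(\langle\alpha\rangle)$ on $|\Re\alpha|\le\frac14$, uniformly in $m$.

**(F2)** (Heath-Brown [4, Theorem 2].) For $\Re\alpha\ge0$,
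$$\sum\nolimits^*_{m\sim X}|L_m(\alpha)|^4\ll_\varepsilon(X\langle\alpha\rangle)^{1+\varepsilon},$$
where $m=1$ is omitted if $|\alpha-\frac12|<\frac14$.

**(F3)** ([9, Lemma 2.3].) For odd $n$ let
$$G_k(n)=\Big(\frac{1-i}2+\Big(\frac{-1}n\Big)\frac{1+i}2\Big)\sum_{a\bmod n}\Big(\frac an\Big)e^{2\pi iak/n}.$$
This is multiplicative in $n$. If $p^\alpha\,\|\,k$, then
$$G_k(p^\beta)=\begin{cases}\phi(p^\beta)&\beta\le\alpha,\ \beta\text{ even},\\ -p^\alpha&\beta=\alpha+1\text{ even},\\ \big(\frac{kp^{-\alpha}}p\big)p^{\alpha+1/2}&\beta=\alpha+1\text{ odd},\\ 0&\text{otherwise.}\end{cases}$$

**(F4)** Hurwitz's formula [11, §2.17] gives, for odd $n$ and $\Re w<0$,
$$L\big(w,(\tfrac\cdot n)\big)=n^{-w}\sum_{k\ne0}\gamma_{\operatorname{sgn}k}(w)|k|^{w-1}G_k(n),$$
where $\gamma_\pm(1-s)=(2\pi)^{-s}\Gamma(s)(\cos\pm\sin)(\pi s/2)$. By Stirling's formula, $\gamma_\pm(w)\ll\langle w\rangle$ for $|\Re w|\le\frac14$.

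**(F5)** Put $\zeta_1(\alpha)=\alpha\zeta(1+\alpha)$. The function $1/\zeta_1$ and each of its derivatives are bounded on $\Re\alpha\ge0$. This follows from the classical bound for $1/\zeta$ in the zero-free region [11, §3.11] and Cauchy's formula.

### Two elementary estimates

**Lemma 4.** (a) Fix linearly independent $\ell_1,\dots,\ell_r\in\mathbb R^n$. Uniformly in $x\in\mathbb R^n$ and in nonzero real numbers $c_j$,
$$\int_{\mathbb R^n}\frac{h(t)e^{ix\cdot t}}{\prod_j(c_j+i\ell_j\cdot t)}\,dt\ll\max_{|\beta|\le n+1}\|\partial^\beta h\|_{L^1}.$$

(b) Fix a product $q$ of $r$ nonzero linear forms. If $f$ is holomorphic on the closed ball of radius $\rho$ about $u$, then $|f(u)|\ll\rho^{-r}\sup|qf|$, the supremum being over that ball.

*Proof.* (a) Write $(c+i\theta)^{-1}=\pm\int_0^\infty e^{\mp v(c+i\theta)}dv$, with $\pm$ the sign of $c$. The integral is then at most $\int_{\mathbb R^r}|\check h(x-\sum v_j\ell_j)|\,dv$, where $\check h(\xi)=\int h(t)e^{i\xi\cdot t}dt$. Now use $\check h(\xi)\ll\langle\xi\rangle^{-n-1}\max\|\partial^\beta h\|_{L^1}$.

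(b) By iteration it suffices to treat $r=1$. Restrict to a complex line through $u$, in a fixed direction along which $q$ is nonconstant. One of the circles of radii $\rho/3$ and $\rho$ about $u$ is at distance at least $\rho/3$ from the zero of $q$. Apply the maximum principle on that circle. ∎

### The main term

**Lemma 5.** (a) $M(u,y)$ is holomorphic for $|\Re u_j|<\frac15$, and $M(0,y)$ is a polynomial in $y$ of degree at most 10. For $|\Re u_j|\le\frac1{10}$ and $y\ge0$,
$$M(u,y)\ll\langle u\rangle^{O(1)}\langle y\rangle^{16}e^{y|\Re u|_1/2}.$$

(b) Uniformly for $x\in\mathbb R^4$ and $y\ge0$,
$$\mathfrak m(x,y):=\int_{(0)}\Delta(u)M(u,y)e^{u\cdot u+x\cdot u}\,du\ll1.$$

(c) If $u$ is fixed and all $\Re u_j>0$, then $X^{-1}\sum_{d\le X}\prod_jL_{2d}(u_j)\to D(u)$ as $X\to\infty$.

*Proof.* (a) For $\Re u_j\ge-\frac15$, the Euler factor of $D$ at an odd prime $p$ is $1+\sum_{i\le j}p^{-1-u_i-u_j}+O(p^{-6/5})$. Hence $D(u)/\prod_{i\le j}\zeta(1+u_i+u_j)$ is holomorphic and bounded there. So $\Delta^+M$ is holomorphic.

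The function $M$ is invariant under the reflections $u_j\mapsto-u_j$ and $u_i\leftrightarrow\pm u_j$, while $\Delta^+$ changes sign under each. Thus $\Delta^+M$ vanishes on every hyperplane of $\Delta^+=0$, and $M$ is holomorphic. The bound follows from Lemma 4(b) with $q=\Delta^+$ and $\rho=1/(20\langle y\rangle)$.

On the line $u=\alpha(1,2,3,4)$, each term of $M$ has a pole of order at most 10 at $\alpha=0$. Its constant Laurent coefficient is therefore a polynomial in $y$ of degree at most 10.

(b) Move to $\Re u_j=j\rho$ with $\rho=10^{-3}/(1+|x|+y)$, and treat the 16 terms of $M$ separately. We have $\Delta(u)=\pm\Delta(\nu u)$, and every $u_i\pm u_j$ with $i\ne j$ has nonzero real part. Apply (2.1) at $\nu u$, and then Lemma 4(a).

(c) Möbius inversion gives, for odd $n$,
$$\sum_{d\le X}\Big(\frac{2d}n\Big)=1_{n=\square}\,\frac{4X}{\pi^2}\prod_{p\mid n}\frac p{p+1}+O(n\sqrt X).$$
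So $f(\alpha)=X^{-1}\sum_{d\le X}\prod_jL_{2d}(u_j+\alpha)-D(u+\alpha\mathbf 1)$ is $O(X^{-1/2})$ on $\Re\alpha=2$. By (F2) it is $O_{u,\varepsilon}(X^\varepsilon\langle\alpha\rangle^2)$ on $\Re\alpha=-\frac12\min_j\Re u_j$. The three-lines theorem for $f(\alpha)e^{\alpha^2}$, with $\varepsilon$ small, gives $f(0)\to0$. ∎

## 3. Poisson summation

Let $\kappa(u_1,u_2)=(1-4u_1^2)(1-4u_2^2)$. For $m\ne0$ and $t,x,T\in\mathbb R^2$ define
$$F_m(t)=\delta(it)\kappa(it)L_m(it_1)L_m(it_2),\qquad V_m(x,T)=\int_{\mathbb R^2}F_m(t)e^{-|t-T|^2+ix\cdot t}\,dt,$$
$$S(X;x,T)=\sum\nolimits^*_{m\sim X}|V_m(x,T)|^2 .$$
Note that $\overline{V_m(x,T)}=V_m(x,-T)$.

For $A\ge18$ and $0\le\varepsilon\le\frac18$, let $\mathbf H(A,\varepsilon,B)$ be the statement
$$S(X;x,T)\le BX^{1+\varepsilon}\langle T\rangle^A\qquad\text{for all }X\ge1\text{ and }x,T\in\mathbb R^2 .$$
If $\varepsilon>0$, then (F2) and Cauchy–Schwarz show that $\mathbf H(A,\varepsilon,B)$ holds for some finite $B$.

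**In Sections 3 and 4, implied constants may depend on $A$, but not on $\varepsilon$ or $B$.** The exponents $C_0,C_1$ are absolute integers, independent of $A$.

### Separation of variables

For a smooth, sufficiently decaying function $h$ on $\mathbb R^n$, put
$$h^\sharp(\xi,T)=(2\pi^3)^{-n/2}\int h(t)e^{-|t-T|^2-i\xi\cdot t}dt.$$
Fourier inversion in $\xi$, followed by integration in $T$, gives
$$h(t)=\iint h^\sharp(\xi,T)e^{-|t-T|^2+i\xi\cdot t}\,d\xi\,dT.\tag{3.1}$$

**Lemma 6.** Assume $\mathbf H(A,\varepsilon,B)$. Let $h_m$ be smooth functions on $\mathbb R^4$ whose derivatives of order at most 5 are bounded by $\langle t\rangle^{-A-5}$. Then, uniformly in $x\in\mathbb R^4$ and $X\ge1$,
$$\sum\nolimits^*_{m\sim X}\Big|\int_{\mathbb R^4}\Delta(it)\prod_jL_m(it_j)\,h_m(t)e^{ix\cdot t}\,dt\Big|\ll BX^{1+\varepsilon}.$$

*Proof.* Let $f_m(t)=h_m(t)/(\kappa(it')\kappa(it''))$. Integration by parts gives $f_m^\sharp(\xi,T)\ll\langle\xi\rangle^{-5}\langle T\rangle^{-A-5}$, uniformly in $m$. By (3.1), the integral equals
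$$\iint f_m^\sharp(\xi,T)\,V_m(x'+\xi',T')\,V_m(x''+\xi'',T'')\,d\xi\,dT.$$
By Cauchy–Schwarz, the sum over $m$ of the absolute value of the product of the two factors $V_m$ is at most $BX^{1+\varepsilon}\langle T\rangle^A$. Now integrate over $\xi$ and $T$. ∎

### The dual Dirichlet series

**Lemma 7.** Let $a\ge1$ be odd, and let $k=mr^2$ with $m$ squarefree and $r\ge1$. For $\Re z_j>1$,
$$\mathcal G_{a,k}(z):=\sum_{(n,2a)=1}\tau_z(n)\frac{G_k(n)}n=\frac{\prod_jL_m(z_j)}{\prod_{i\le j}\zeta(1+z_i+z_j)}\,R_{a,k}(z),$$
where $R_{a,k}$ is holomorphic and $O((ar)^{1/10})$ for $\Re z_j\ge-\frac1{100}$.

*Proof.* Put $y_j=p^{-1/2-z_j}$ and $\chi=(\frac mp)$. The Euler factor of $R_{a,k}$ at $p$ is that of $\mathcal G_{a,k}$ multiplied by $\prod_j(1-\chi y_j)\prod_{i\le j}(1-y_iy_j)^{-1}$.

Suppose $p\nmid2ar$. By (F3), the Euler factor of $\mathcal G_{a,k}$ is $1+\chi\sum y_j$ if $p\nmid m$, and $1-\sum_{i\le j}y_iy_j$ if $p\mid m$. In both cases the terms of degree 1 and 2 cancel in the factor of $R_{a,k}$. That factor is therefore $1+O(p^{-1.47})$.

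If $p\mid2a$, the factor of $R_{a,k}$ is $O(1)$. If $p\nmid2a$ and $p^b\,\|\,r$ with $b\ge1$, only $n=p^\beta$ with $\beta\le2b+2\le4b$ contribute. Since $|G_k(n)|\le n$, the factor is $O(b^4p^{b/25})$. Multiplying these bounds proves the lemma. ∎

### The summation formula

A *test function* is a function $\Theta(u,w)$, holomorphic on
$$\Omega=\{-\tfrac14\le\Re u_j\le4,\ |\Re w|\le3\},$$
such that $\|\Theta\|_r:=\sup_\Omega|\Theta(u,w)|\langle(u,w)\rangle^r$ is finite for every $r$. For odd $a\ge1$, $\eta\in\{1,-1,2\}$, $x\in\mathbb R^4$ and $Y>0$, put
$$I_{a,\eta}(x,Y)=\int_{(3)}\int_{(2)}\Delta(u)\Theta(u,w)e^{x\cdot u}Y^w\sum_{m\ge1}m^{-w}\prod_jL_{\eta a^2m}(u_j)\,dw\,du .$$

The sum over $m$ equals $\sum_{(n,2a)=1}\tau_u(n)n^{-1/2}(\frac\eta n)L(w,(\frac\cdot n))$. By (F4) and Phragmén–Lindelöf, $(w-1)L(w,(\frac\cdot n))\ll n^{5/4}\langle w\rangle^2$ for $-\frac14\le\Re w\le2$. We may therefore move $w$ to $\Re w=-\frac14$, passing the pole at $w=1$, and insert (F4). Since $(\frac\eta n)G_k(n)=G_{\eta k}(n)$, we obtain
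$$I_{a,\eta}(x,Y)=I^{(0)}+\sum_{k\ne0}I^{(k)},$$
where
$$I^{(0)}=Y\int_{(3)}\Delta(u)\Theta(u,1)e^{x\cdot u}\sum_{\substack{n=\square\\(n,2a)=1}}\frac{\tau_u(n)\phi(n)}{n^{3/2}}\,du,\tag{3.2}$$
$$I^{(k)}=\int_{(3)}\int_{(-1/4)}\Delta(u)\Theta(u,w)e^{x\cdot u}Y^w\gamma_{\operatorname{sgn}k}(w)|k|^{w-1}\mathcal G_{a,\eta k}(z)\,dw\,du,\tag{3.3}$$
and $z_j=u_j+w-\frac12$.

**Lemma 8.** Assume $\mathbf H(A,\varepsilon,B)$, and put $N=e^{x\cdot\mathbf 1}$. Then
$$\sum_{k\ne0,\ \eta k\ne\square}|I^{(k)}|\ll Ba^{1/10}N^{1/2}(N/Y)^\varepsilon\|\Theta\|_{A+20}.$$
If $\Theta$ vanishes on the five hyperplanes $w=1$ and $u_j+w=1$, then $I_{a,\eta}(x,Y)$ itself satisfies this bound.

*Proof.* Put $K=N/Y$ and write $\eta k=mr^2$ with $m$ squarefree. Use $(z,w)$ as variables in (3.3), so that $e^{x\cdot u}Y^w=N^{1/2}e^{x\cdot z}K^{-w}$.

Insert Lemma 7 and move to $\Re z_j=0$. If $|k|\le K$, then also move to $\Re w=\frac14$. No pole is crossed when $m\ne1$. On the new lines $\Re u_j\in\{\frac14,\frac34\}$, and
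$$\big|K^{-w}|k|^{w-1}\big|=|k|^{-1}\min(|k|/K,\,K/|k|)^{1/4}.$$

Since $u_1-u_2=z_1-z_2$ and $u_3-u_4=z_3-z_4$, we have the key identity
$$\frac{\Delta(u)}{\prod_{i\le j}\zeta(1+z_i+z_j)}=\Delta(z)\cdot\frac{16\,u_1u_2u_3u_4(u_1+u_2)(u_3+u_4)\prod_{i\le2<j}(z_i+z_j)}{\prod_{i\le j}\zeta_1(z_i+z_j)}.\tag{3.4}$$
By (F5), the last fraction and its derivatives are $O(\langle(z,w)\rangle^{10})$ on our lines. Derivatives of $\Theta$ and $R_{a,\eta k}$ are controlled by Cauchy's formula. Integrating over $w$ first, we obtain
$$I^{(k)}=\frac{N^{1/2}(ar)^{1/10}\|\Theta\|_{A+20}}{|k|}\min\Big(\frac{|k|}K,\frac K{|k|}\Big)^{1/4}\int_{\mathbb R^4}\Delta(it)\prod_jL_m(it_j)\,h_k(t)e^{ix\cdot t}dt,$$
where the derivatives of $h_k$ of order at most 5 are $O(\langle t\rangle^{-A-5})$.

Fix $r$ and apply Lemma 6 in each range $m\sim2^l$. Since $|k|\asymp2^lr^2$ and $\varepsilon\le\frac18$, the sum over $k$ is
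$$\ll Ba^{1/10}N^{1/2}\|\Theta\|_{A+20}\sum_{r\ge1}r^{-19/10}\sum_{l\in\mathbb Z}2^{l\varepsilon}\min\Big(\frac{2^lr^2}K,\frac K{2^lr^2}\Big)^{1/4}.$$
The inner sum is $O((K/r^2)^\varepsilon)$, which proves the first claim.

Under the vanishing hypothesis, $I^{(0)}=0$ and $\Theta$ cancels the poles of $L_1(z_j)$ at $z_j=\frac12$. The argument above then covers $m=1$ as well. ∎

**Lemma 9.** Let $a=1$, $\eta=\pm1$ and $Y\ge1$. Suppose $\Theta$ vanishes on the four hyperplanes $u_j=\frac12$. Then, uniformly in $x$,
$$|I^{(0)}|+\Big|\sum_{r\ge1}I^{(\eta r^2)}\Big|\ll Y\|\Theta\|_{C_0}.$$

*Proof.* Put $s=1-w$. By (F3), for odd $p$,
$$\sum_{b\ge0}p^{-2bs}G_{p^{2b}}(p^\beta)=\begin{cases}\phi(p^\beta)p^{-\beta s}(1-p^{-2s})^{-1}&\beta\text{ even},\\ p^{\beta-1/2-(\beta-1)s}&\beta\text{ odd}.\end{cases}$$
Hence $\sum_{r\ge1}r^{-2s}\mathcal G_{1,r^2}(z)=\zeta(2s)W(u,s)$, where
$$W(u,s)=\prod_{p>2}\Bigg(1+\Big(1-\frac1p\Big)\sum_{\beta\ge2\text{ even}}\frac{\tau_u(p^\beta)}{p^{\beta/2}}+\frac{p^s-p^{-s}}{\sqrt p}\sum_{\beta\text{ odd}}\frac{\tau_u(p^\beta)}{p^{\beta/2}}\Bigg).$$
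This product converges absolutely for $\Re u_j>|\Re s|$. Therefore
$$\sum_{r\ge1}I^{(\eta r^2)}=Y\int_{(3)}\int_{(5/4)}\Delta(u)\Theta(u,1-s)e^{x\cdot u}Y^{-s}\gamma_\eta(1-s)\zeta(2s)W(u,s)\,ds\,du.$$

Let $\rho=10^{-3}/\langle x\rangle$, and move $s$ to $\Re s=\rho$. We cross only the pole at $s=\frac12$, where
$$W(u,\tfrac12)=\prod_jL_1(u_j)\prod_{p>2}\Big(1-\frac1p+\frac1p\prod_j(1-p^{-1/2-u_j})\Big).$$
The product over $p$ is bounded for $\Re u_j\ge0$, and $\Theta$ cancels the poles of $L_1(u_j)$. Moving to $\Re u_j=0$ shows that the residue is $O(Y^{1/2}\|\Theta\|_{C_0})$.

In the remaining integral move to $\Re u_j=2\rho$. There $|e^{x\cdot u}Y^{-s}|\ll1$. Comparing Euler factors gives
$$W(u,s)=W_0(u,s)\prod_{i\le j}\zeta(1+u_i+u_j)\prod_j\frac{\zeta(1+u_j-s)}{\zeta(1+u_j+s)},$$
with $W_0$ holomorphic and bounded for $|\Re u_j|,|\Re s|\le\frac1{100}$. By (2.1), the integrand is thus
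$$e^{x\cdot u}Y^{-s}\,f(u,s)\,\frac{q_{13}q_{24}-q_{14}q_{23}}s,$$
where
$$q_{ij}=\frac{(u_i+s)(u_j+s)}{(u_i+u_j)(u_i-s)(u_j-s)}=\frac1{u_i+u_j}+\frac{2s}{(u_i-s)(u_j-s)}.$$
By (F5), the derivatives of $f$ of order at most 6 have $L^1$ norm $O(\|\Theta\|_{C_0})$ on our lines, uniformly in $\rho$.

Expanding $q_{13}q_{24}/s$ gives
$$\frac1{s(u_1+u_3)(u_2+u_4)}+\frac2{(u_1+u_3)(u_2-s)(u_4-s)}+\frac2{(u_2+u_4)(u_1-s)(u_3-s)}+\frac{4s}{\prod_j(u_j-s)}.$$
In each denominator the linear forms are independent and have nonzero real part. The same holds for $q_{14}q_{23}/s$. Lemma 4(a) now gives the required bound.

Finally, the series in (3.2) is $W(u,0)$. So $I^{(0)}$ is bounded by moving to $\Re u_j=2\rho$ and applying (2.1) and Lemma 4(a). ∎

## 4. A mean value estimate without logarithms

**Proposition 10.** $\mathbf H(A,0,B)$ holds for some absolute constants $A$ and $B$.

*Proof.* Put $C_1=\max(28,C_0+8)$ and $A=100(C_1+4)$. Fix $0<\varepsilon\le\frac18$, and let $B$ be the least number $\ge1$ for which $\mathbf H(A,\varepsilon,B)$ holds. We show that $B\ll1$ uniformly in $\varepsilon$. Letting $\varepsilon\to0$ then proves the proposition.

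Let $X\ge1$ and $x,T\in\mathbb R^2$. Write
$$B_T=B\langle T\rangle^A,\qquad\lambda=\max(1,e^{x_1+x_2}/X).$$

*Step 1: a sum over all integers.* Take
$$\Theta(u,w)=\kappa(u')\kappa(u'')\exp\Big(w^2+\sum_j(u_j-i\tilde T_j)^2\Big),\qquad\tilde T=(T,-T).$$
Then $\|\Theta\|_r\ll_r\langle T\rangle^{r+8}$. Moving to $\Re u=0$ for each $m$, we find
$$\sum_{\eta=\pm1}I_{1,\eta}\big((x,x),Y\big)=\frac1{(2\pi)^4\,2\sqrt\pi}\sum_{m\ne0}e^{-\frac14\log^2(|m|/Y)}|V_m(x,T)|^2 .$$

Let $P\ge2$ and $Y=XP^2$. Here $N=e^{2(x_1+x_2)}\le\lambda^2X^2$, so $N^{1/2}(N/Y)^\varepsilon\le\lambda^2X^{1+\varepsilon}$. Lemmas 8 and 9 and positivity give
$$\sum_{Y\le|m|<8Y}|V_m(x,T)|^2\ll\langle T\rangle^{C_1}\big(XP^2+B_T\lambda^2X^{1+\varepsilon}\big).\tag{4.1}$$

*Step 2: enlarging the family, after Li.* Let $p\in(P,2P]$ be prime. By (2.2), $V_{mp^2}(x,T)-V_m(x,T)$ is a linear combination of the three values $V_m(x-b\log p,T)$ with $b\in\{(1,0),(0,1),(1,1)\}$. The coefficients have absolute value at most $p^{-1/2}$. Hence
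$$S(X;x,T)\le4\sum\nolimits^*_{m\sim X}|V_{mp^2}(x,T)|^2+\frac{12}PB_TX^{1+\varepsilon}.$$

Average over the $\gg P/\log P$ choices of $p$. The integers $mp^2$ are distinct, and they lie in the range of (4.1). Therefore
$$S(X;x,T)\ll\langle T\rangle^{C_1}X^{1+\varepsilon}\lambda^2\big(P^2+B_TP^{-1/2}\big).$$
The choice $P=2B_T^{2/5}$ gives $S\ll\langle T\rangle^{C_1}X^{1+\varepsilon}\lambda^2B_T^{4/5}$. Take the geometric mean of this bound, with weight $\frac1{20}$, and the bound $S\le B_TX^{1+\varepsilon}$, with weight $\frac{19}{20}$. We obtain
$$S(X;x,T)\ll\langle T\rangle^{C_1}X^{1+\varepsilon}\lambda^{1/10}B_T^{99/100}.\tag{4.2}$$

*Step 3: removing $\lambda$.* Let $\mathcal J$ be the set of $j\in\{1,2\}$ with $x_j>\frac12\log X$. For $j\in\mathcal J$ put $x_j^*=\log X-x_j$ and $T_j^*=-T_j$, and leave the other coordinates unchanged. Then $e^{x_1^*+x_2^*}\le X$.

Substitute $t_j\mapsto-t_j$ for $j\in\mathcal J$ and apply (F1). This gives
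$$V_m(x,T)=\pm\int F_m(t)h_m(t)e^{ix^*\cdot t}dt,\qquad h_m(t)=e^{-|t-T^*|^2}\prod_{j\in\mathcal J}\Big(\frac{|m|}X\Big)^{it_j}\psi_m(it_j).$$
In the definition of $h_m^\sharp$, shift each $t_j$ by $\pm i/4$. Uniformly for $m\sim X$, this yields
$$h_m^\sharp(\xi,U)\ll\langle T\rangle^2e^{-|\xi|_1/4-|U-T^*|^2/4}.$$
By (3.1) and Minkowski's inequality,
$$S(X;x,T)^{1/2}\ll\langle T\rangle^2\iint e^{-|\xi|_1/4-|U-T^*|^2/4}\,S(X;x^*+\xi,U)^{1/2}\,d\xi\,dU.$$

At the point $x^*+\xi$ we have $\lambda\le e^{|\xi|_1}$. So (4.2) gives
$$S(X;x,T)\ll B^{99/100}X^{1+\varepsilon}\langle T\rangle^{C_1+4+99A/100}=B^{99/100}X^{1+\varepsilon}\langle T\rangle^A$$
for all $X,x,T$. By the minimality of $B$, we have $B\ll B^{99/100}$. Since $B$ is finite, $B\ll1$. ∎

From now on $A$ is fixed, and we use Lemmas 6 and 8 with $\varepsilon=0$ and $B\ll1$.

## 5. The smoothed moment

Let $\Phi$ be smooth and supported in $[\frac14,4]$. Put $J=A+50$, $\|\Phi\|=\max_{j\le J}\sup|\Phi^{(j)}|$, and
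$$\Xi(u,v)=e^{u\cdot u}\int_0^\infty\Phi(t)t^v\,dt.$$
In any fixed vertical strip the last integral is $O(\|\Phi\|\langle v\rangle^{-J})$. Define
$$\mathcal Z(u,v)=\sum_dd^{-1-v}\prod_j\Lambda_d(u_j),\qquad\Pi(u,v)=\Delta^+(u)\prod_{\nu\in\{\pm1\}^4}\Big(v-\frac{\nu\cdot u}2\Big).$$
By (F2) and the evenness of $\Lambda_d$, the series $\mathcal Z$ converges absolutely on the convex set
$$\mathcal A=\{\Re v>\tfrac12|\Re u|_1\},$$
with polynomial growth in vertical strips. It is even in each $u_j$.

For $(x,y)\in\mathbb R^4\times\mathbb R$, let $\operatorname{dist}(x,y)$ be the Euclidean distance to the ray $\{0\}\times[0,\infty)$. This is a convex function, and it is at least $|x|$.

### Exponential decay

**Proposition 11.** For $\sigma>0$ let
$$h(x,y)=\int_{(0)}\int_{(\sigma)}\Pi(u,v)\,\Xi(u,v)\,\mathcal Z(u,v)\,e^{x\cdot u+yv}\,dv\,du,$$
which does not depend on $\sigma$. Then $h(x,y)\ll\|\Phi\|e^{-\operatorname{dist}(x,y)/10}$.

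*Proof.* Taking $\sigma=1$ gives $h\ll\|\Phi\|e^y$. It therefore suffices to prove
$$h(x,y)\ll\|\Phi\|e^{-|x|/5}\qquad\text{for all }y,\tag{5.1}$$
and to take the geometric mean of the two bounds when $y<0$. Since $h$ is odd in each $x_j$, we may assume that all $x_j\le0$.

Move to $\Re v=7$ and then to $\Re u_j=3$. Put
$$w=1+v-\tfrac12u\cdot\mathbf 1,\qquad X=e^y,\qquad\tilde x=x+\tfrac y2\mathbf 1,\qquad\Theta(u,w)=\frac{\Pi(u,v)}{\Delta(u)}\,\Xi(u,v)\prod_jg(u_j).$$
Then
$$Xh(x,y)=\int_{(3)}\int_{(2)}\Delta(u)\Theta(u,w)e^{\tilde x\cdot u}X^w\sum_dd^{-w}\prod_jL_{2d}(u_j)\,dw\,du.$$

Here $\Theta$ is a test function with $\|\Theta\|_{A+20}\ll\|\Phi\|$. Since $v-\frac12\nu\cdot u=w-1+\sum_{\nu_j=-1}u_j$, it vanishes on $w=1$ and on each $u_j+w=1$. Also $N=e^{\tilde x\cdot\mathbf 1}=X^2e^{-|x|_1}$.

Extend the sum to all odd $n$ using $\mu^2(n)=\sum_{a^2\mid n}\mu(a)$, and split it at $a_0=e^{|x|_1/4}$.

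*The terms $a\le a_0$.* Write $n=a^2m$, and write the sum over odd $m$ as the sum over all $m$ minus the sum over even $m$. Since $L_{4k}=L_k$, these terms contribute
$$\sum_{\substack{a\le a_0\\ a\text{ odd}}}\mu(a)\Big(I_{a,2}\big(\tilde x,\tfrac X{a^2}\big)-I_{a,1}\big(\tilde x,\tfrac X{2a^2}\big)\Big).$$
By Lemma 8, this is $\ll\|\Phi\|\,a_0^{11/10}Xe^{-|x|_1/2}$.

*The terms $a>a_0$.* Write $n=db^2$ with $d$ squarefree. The coefficient $\sum_{a\mid b,\,a>a_0}\mu(a)$ vanishes unless $b>a_0$, and it is $O(b^{1/20})$.

For each pair $(d,b)$ move to $\Re u=0$. If $db^2\le X$, also move to $\Re w=0$. Use (2.2) to replace $L_{2db^2}$ by $L_{2d}$. The resulting finite Euler product and its derivatives are $O(b^{1/20})$. By Lemma 6 with $m=2d$, these terms contribute
$$\ll\|\Phi\|\sum_{b>a_0}b^{1/10}\sum_{l\in\mathbb Z}2^l\min\Big(1,\frac X{2^lb^2}\Big)^2\ll\|\Phi\|Xa_0^{-9/10}.$$

Both contributions are $O(\|\Phi\|Xe^{-9|x|_1/40})$, which proves (5.1). ∎

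### Division by linear forms

Let $\mathcal C_c$ be the space of continuous functions $f$ on $\mathbb R^5$ with finite norm $\sup|f|e^{c\operatorname{dist}}$. For $f\in\mathcal C_c$, the Laplace transform $\hat f(\omega)=\int f(\xi)e^{-\xi\cdot\omega}d\xi$ converges absolutely and is holomorphic on the convex tube
$$\mathcal T_c=\{\omega=(u,v):\ |\Re\omega|<c,\ \Re v>0\}.$$

**Lemma 12.** Let $0<c'<c$, and let $\ell=(\ell_0,\ell_5)\in\mathbb R^4\times\mathbb R$ with $\ell_0\ne0$. Suppose $f\in\mathcal C_c$ and $\hat f$ vanishes on $\{\ell\cdot\omega=0\}\cap\mathcal T_c$. Then $\hat f=(\ell\cdot\omega)\hat f_1$ on $\mathcal T_{c'}$ for some $f_1\in\mathcal C_{c'}$ with $\|f_1\|_{\mathcal C_{c'}}\ll_{c,c',\ell}\|f\|_{\mathcal C_c}$.

*Proof.* Since $\ell_0\ne0$, there is a real point $\omega_0\in\mathcal T_c$ with $\ell\cdot\omega_0=0$. The Fourier transform of the integrable function $f(\xi)e^{-\xi\cdot\omega_0}$ vanishes on $\ell^\perp$. By Fourier uniqueness, this function integrates to zero along almost every line parallel to $\ell$. The exponential is constant on such lines. By continuity, $\int_{\mathbb R}f(\xi+r\ell)\,dr=0$ for every $\xi$.

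We may therefore define
$$f_1(\xi)=\int_0^\infty f(\xi-r\ell)\,dr=-\int_0^\infty f(\xi+r\ell)\,dr.$$
By convexity, $\operatorname{dist}\ge\operatorname{dist}(\xi)$ along at least one of these two half-lines. Using that one, for $\xi=(x,y)$ we get
$$|f_1(\xi)|\le\|f\|_{\mathcal C_c}\,e^{-c'\operatorname{dist}(\xi)}\int_{\mathbb R}e^{-(c-c')|x+r\ell_0|}dr\ll\|f\|_{\mathcal C_c}\,e^{-c'\operatorname{dist}(\xi)}.$$
The derivative of $f_1$ along $\ell$ is $f$, so integration by parts completes the proof. ∎

### The asymptotic formula

For $x'\in\mathbb R^2$ define
$$U_d(x')=\int_{(0)}\delta(u')\Lambda_d(u_1)\Lambda_d(u_2)e^{u'\cdot u'+x'\cdot u'}du'.$$
This is real, because the integrand takes conjugate values at conjugate points.

**Proposition 13.** For $X\ge1$ and $x\in\mathbb R^4$,
$$\sum_d\Phi\Big(\frac dX\Big)U_d(x')U_d(x'')=\int_1^\infty\Phi\Big(\frac tX\Big)\mathfrak m(x,\log t)\,dt+O\big(\|\Phi\|Xe^{-|x|/20}\big).$$

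*Proof.* Put
$$\mathcal Z_0(u,v)=\int_1^\infty M(u,\log t)\,t^{-1-v}dt=\sum_\nu\frac{\mathcal D(\nu u)}{v-\nu\cdot u/2}.$$
By Lemma 5(a), the integral is holomorphic on $\mathcal A\cap\mathcal T_{1/10}$. The second expression shows that $\Pi\mathcal Z_0$ is holomorphic for $|\Re u_j|<\frac15$ and all $v$, and is $\ll\langle u\rangle^{O(1)}\langle v\rangle^{15}$ there.

Define $h_0$ as $h$ was defined, but with $\mathcal Z-\mathcal Z_0$ in place of $\mathcal Z$. The part coming from $\mathcal Z_0$ is $O(\|\Phi\|e^{-|(x,y)|/10})$, as one sees by moving to $\Re(u,v)=-\frac1{10}(x,y)/|(x,y)|$. With Proposition 11, this shows that $h_0\in\mathcal C_{1/10}$, with norm $O(\|\Phi\|)$.

By Fourier inversion on $\Re u=0$ and the identity theorem,
$$\hat h_0=\Pi\,\Xi\,(\mathcal Z-\mathcal Z_0)\qquad\text{on }\mathcal A\cap\mathcal T_{1/10}.\tag{5.2}$$

The polynomial $\Pi$ is a product of 32 pairwise non-proportional real linear forms, each involving $u$. We claim that $\hat h_0$ vanishes on each of the 32 hyperplanes inside $\mathcal T_{1/10}$. Each intersection is convex, so it suffices to check a nonempty relatively open piece.

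* The hyperplanes of $\Delta^+=0$ meet $\mathcal A\cap\mathcal T_{1/10}$, where $\mathcal Z-\mathcal Z_0$ is holomorphic. For these the claim follows from (5.2).
* For the hyperplane $v=\frac12u\cdot\mathbf 1$, take $u$ with small positive real parts and $\Delta^+(u)\ne0$. Put $v=\frac12u\cdot\mathbf 1+\theta$ and let $\theta\downarrow0$. Lemma 5(c) and partial summation give $\theta\mathcal Z(u,v)\to\mathcal D(u)$. Clearly also $\theta\mathcal Z_0(u,v)\to\mathcal D(u)$. So (5.2) tends to 0.
* The other 15 hyperplanes follow because $\hat h_0$ is odd in each $u_j$.

Apply Lemma 12 successively to the 24 linear factors of $\Pi/\Delta$, decreasing $c$ from $\frac1{10}$ to $\frac1{20}$ in equal steps. After each division, the quotient still vanishes on the remaining hyperplanes, by continuity. We obtain $h_1\in\mathcal C_{1/20}$, of norm $O(\|\Phi\|)$, with
$$\hat h_1=\Delta\,\Xi\,(\mathcal Z-\mathcal Z_0)\qquad\text{on }\mathcal A\cap\mathcal T_{1/20}.$$

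Invert the Laplace transform on $\Re u=0$, $\Re v=\frac1{40}$, where all sums and integrals converge absolutely. Mellin inversion in $v$ gives
$$Xh_1(x,\log X)=\sum_d\Phi\Big(\frac dX\Big)U_d(x')U_d(x'')-\int_1^\infty\Phi\Big(\frac tX\Big)\mathfrak m(x,\log t)\,dt .$$
The bound for $h_1$ proves the proposition. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

For $X\ge1$ put
$$E_X(u)=\sum_{X<d\le2X}\prod_j\Lambda_d(u_j)-\int_X^{2X}M(u,\log t)\,dt,$$
and let
$$e_X(x)=\int_{(0)}\Delta(u)E_X(u)e^{u\cdot u+x\cdot u}du=\sum_{X<d\le2X}U_d(x')U_d(x'')-\int_X^{2X}\mathfrak m(x,\log t)\,dt.$$
We first show that $e_X(x)$ decays exponentially in $x$.

Let $0<\theta\le1$. Choose smooth functions $\Phi,\Psi$ with values in $[0,1]$, supported in $[\frac12,3]$, such that
$$|\Phi-1_{(1,2]}|\le\Psi,\qquad\int\Psi\ll\theta,\qquad\|\Phi\|,\|\Psi\|\ll\theta^{-J}.$$
Proposition 13 and Lemma 5(b) give
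$$e_X(x)\ll X\theta+X\theta^{-J}e^{-|x|/20}+\sum_d\Psi\Big(\frac dX\Big)|U_d(x')U_d(x'')|.\tag{6.1}$$

The right side is symmetric in $x'$ and $x''$, so we may assume $|x'|\ge|x''|$. Then $|(x',x')|\ge|x|$. Apply Proposition 13 at the point $(x',x')$, together with Lemma 5(b):
$$\sum_d\Psi\Big(\frac dX\Big)U_d(x')^2\ll X\theta+X\theta^{-J}e^{-|x|/20}.$$
Apply the same two results at $(x'',x'')$, with a fixed smooth majorant of $1_{[1/2,3]}$:
$$\sum_d\Psi\Big(\frac dX\Big)U_d(x'')^2\ll X.$$

Choose $\theta$ by $\theta^{J+1}=e^{-|x|/20}$, and use Cauchy–Schwarz in (6.1). We obtain
$$e_X(x)\ll X\theta^{1/2}=Xe^{-c_1|x|},\qquad c_1=\frac1{40(J+1)}.$$

By Fourier inversion and analytic continuation,
$$\Delta(u)e^{u\cdot u}E_X(u)=\int_{\mathbb R^4}e_X(x)e^{-x\cdot u}dx\ll X\qquad\text{for }|\Re u|\le c_1/2.$$
The function $E_X$ is holomorphic in this region. Lemma 4(b), with $q=\Delta$ and $\rho=c_1/4$, gives $E_X(u)\ll_{T_0}X$ whenever $|\Re u_j|\le c:=c_1/8$ and $|\Im u_j|\le T_0$.

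Apply this with $X/2,X/4,\dots$ in place of $X$, and add. The remaining range, $d<2$ and $t<2$, contributes $O_{T_0}(1)$. ∎

### Proof of Theorem 1

Take $u=0$ in Theorem 2, and note that $\int_1^XM(0,\log t)\,dt=XQ(\log X)-Q(0)$. ∎

### Proof of Corollary 3

Part (a) follows by subtracting two instances of Theorem 1.

For (b), $\Lambda_d(it)$ is real, so $\Lambda_d(it)^4=|g(it)|^4|L(\frac12+it,\chi_{8d})|^4$. We compute $M(it\mathbf 1,y)$ by putting $u=it\mathbf 1+\alpha(1,2,3,4)$ and adding the constant Laurent coefficients at $\alpha=0$ of the 16 terms.

A term in which $\nu$ has $k$ minus signs has a pole of order at most $k(4-k)$. So it contributes $O_t(\langle y\rangle^3)$ unless $k=2$. The six terms with $k=2$ contribute
$$c_0(t)\frac{y^4}{4!}\sum_{\substack{I\subset\{1,2,3,4\}\\|I|=2}}\frac{\big(\sum_{i\in I}i-5\big)^4}{\prod_{i\in I,\,j\notin I}(i-j)}+O_t(\langle y\rangle^3)=\frac{c_0(t)}{12}y^4+O_t(\langle y\rangle^3).$$
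Here $c_0(t)$ is the value of $\mathcal D(u)\prod_{i\le2<j}(u_i+u_j)$ at $u=(it,it,-it,-it)$.

This value is positive, because $\zeta(1+2it)\ne0$ and the Euler factor of $D$ at that point is
$$\frac1{p+1}+\frac p{2(p+1)}\sum_\pm|1\pm p^{-1/2-it}|^{-4}>0.$$
Theorem 2 now gives (b), with $c(t)=c_0(t)/(12|g(it)|^4)$. ∎
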